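\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\D}{\mathbf D}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sw}{\mathsf w}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CY}{\mathcal Y}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[The stable carpet and simple CLE on LQG]{The stable carpet is the simple conformal loop ensemble on Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

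\begin{abstract}
Fix $\kappa\in(8/3,4)$ and let $\Upsilon$ be the carpet of a $\CLE_\kappa$ on an independent $\sqrt\kappa$-Liouville quantum gravity disk. We construct a geodesic metric on $\Upsilon$ which is a measurable function of the field and the loops, induces the Euclidean topology, and turns $\Upsilon$ into the $\alpha$-stable carpet with boundary, where $\alpha=4/\kappa+1/2$. This space is the scaling limit of random planar maps with large faces. The identification matches faces with loops and preserves boundary lengths and volume. Conversely, the metric space, together with the quantum surfaces which fill its faces, determines the embedding into the plane. The proof combines a rigidity theorem for maps which are conformal off the carpet with a martingale argument for metric balls.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

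Take a random planar map decorated by a critical $O(n)$ loop model in the dilute phase, and remove everything inside the outermost loops. The result is a random map with large faces. Le Gall and Miermont \cite{LGM} proved that such maps are tight for the graph distance. Curien, Miermont and Riera \cite{CMR} proved that the limit is unique. It is called the $\alpha$-stable carpet, and it is constructed as an abstract metric measure space.

The same object is expected to be the carpet of a conformal loop ensemble $\CLE_\kappa$ \cite{She,SW} on a Liouville quantum gravity (LQG) surface. This second description comes with a conformal structure, a volume measure and loop lengths \cite{MSW}, but not with a metric. Miller \cite{Mil} began the construction of chemical distances on $\CLE$ carpets, and predicted that a quantum version of his metric describes the limits found in \cite{LGM}. Miller and Tian \cite{MT} completed the Euclidean construction. They state as conjectures that the quantum version is the stable carpet, and that it scales with exponent $\sqrt\kappa/4$ when a constant is added to the field.

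In this article we show that the two descriptions give the same object for every $\kappa\in(8/3,4)$.

\subsection{Main results}

Throughout,
\[
\kappa\in(8/3,4),\qquad \gamma=\sqrt\kappa,\qquad \alpha=\frac4\kappa+\frac12,\qquad a=\alpha+\frac12 .
\]
Let $(\D,h)$ be a $\gamma$-quantum disk with boundary length $\ell$, and let $\Gamma$ be an independent non-nested $\CLE_\kappa$ in $\D$. The carpet $\Upsilon$ is the set of points of $\ol\D$ which no loop surrounds. We parameterize $\partial\D$ and the loops by quantum length, and let $\mu$ be the natural quantum measure on $\Upsilon$ from \cite{MSW}.

Let $\CY_\ell$ be the $\alpha$-stable carpet with boundary length $\ell$. It is the space of \cite{CMR} with one face singled out as the boundary, and it is the scaling limit of Boltzmann maps with a boundary (Proposition~\ref{prop:disk}).

\begin{theorem}\label{thm:main}
There is a metric $\fd$ on $\Upsilon$ with the following properties.
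\begin{enumerate}[(i)]
\item It is a measurable function of the loop-decorated quantum surface $(\D,h,\Gamma)$.
\item Almost surely, it is geodesic and induces the Euclidean topology.
\item For a suitable normalization of $\mu$, the space $(\Upsilon,\fd,\mu)$, decorated by $\partial\D$ and the loops of $\Gamma$, has the law of $\CY_\ell$, decorated by its boundary and its faces.
\item Adding a constant $c$ to $h$ multiplies $\fd$ by $e^{\gamma c/4}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:converse}
The space $(\Upsilon,\fd)$ with its parameterized loops, together with the quantum surfaces surrounded by these loops, a.s.\ determines $(\D,h,\Gamma)$ up to a conformal change of coordinates.
\end{theorem}

We obtain $\fd$ from the planar maps. We do not show that it is the limit of an LQG-weighted version of the approximations in \cite{Mil}, and we prove the scaling rule (iv) only for constants. We do not treat $\kappa\ge4$.

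\subsection{Outline and proof strategy}

A planar map can be explored by peeling, and a $\CLE$ carpet by conformal percolation interfaces (CPIs). The two explorations have the same boundary length processes \cite{BBCK,MSW}, so the two objects can be coupled. The difficulty is that a CPI uses randomness which is not contained in the $\CLE$. Both the metric and the embedding could depend on it. There are four steps.

\begin{enumerate}
\item[Step 1.] In Section~\ref{sec:homeo} we show that the coupling gives a homeomorphism $\pi$ from $\CY_\ell$ to $\Upsilon$. We also show that the squared Euclidean diameters of the images of an $r$-net of metric balls have a sum which tends to $0$ with $r$.
\item[Step 2.] In Section~\ref{sec:rigid} we show that only one conformal structure satisfies this estimate. So the embedding does not depend on the exploration. It follows that other explorations, such as the growth of metric balls, also leave behind quantum disks decorated by $\CLE$s.
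\item[Step 3.] In Section~\ref{sec:indep} we separate two regions of the carpet by a chain of CPIs. Given the chain, the metrics in the two regions are independent. By Step 2 we may instead explore the regions first, and this shows that the chain carries no information about either metric. So the two metrics are independent given $(h,\Gamma)$.
\item[Step 4.] In Section~\ref{sec:meas} we grow a metric ball from $x$. By Step 3, the conditional mean of $\fd(x,y)$ evolves as a continuous martingale of finite variation. It is therefore constant.
\end{enumerate}
Appendix~\ref{app:disk} contains the facts we need about maps with a boundary. Appendix~\ref{app:restr} proves a restriction property of CPIs.

\subsection{Relationship with other work}

The model for our results is the equivalence between the Brownian map and $\sqrt{8/3}$-LQG, due to Miller and Sheffield \cite{MS}. They also deduce measurability from two conditionally independent growth processes. Their growth process is built in the continuum, whereas ours comes from the planar maps. Gwynne and Miller \cite{GMperc} matched peeling with $\SLE_6$ on a surface whose metric was already known.

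There are several recent results on metrics for loop ensembles. The Euclidean carpet metric is in \cite{Mil,MT}, and the intrinsic metric of critical percolation is in \cite{DMMY}. Metrics of dual type on $\CLE_4$ are studied in \cite{Kam,KKMT}.

We use the main theorem of \cite{CMR}, the Markov property of \cite{MSW}, and several estimates of \cite{Mil}. Sierpi\'nski carpets are never conformally removable \cite{Nta}, so Step 2 needs information about both embeddings. The idea of using such two-sided information is due to McEnteggart, Miller and Qian \cite{MMQ}, who adapted the method of Jones and Smirnov \cite{JS} to $\SLE$ curves. Step 4 is a continuous form of an argument of Aldous \cite{Ald} for first passage percolation.

\subsection{Notation}

Constants $c,C>0$ may change from line to line. In an exponent such as $\eps^{C\zeta}$, the constant depends only on $\kappa$. We write $\diam$ for Euclidean diameter and $\diam_\fd$ for diameter in the stable carpet.

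\section{Preliminaries}

\subsection{Conformal loop ensembles}

The loops of $\Gamma$ are simple, and are disjoint from each other and from $\partial\D$. Only finitely many have diameter above a given size. The set $\Upsilon$ is a Sierpi\'nski carpet. By \cite{SSW} there is $\delta_0>0$ such that a.s., for all small $r$,
\begin{equation}\label{eq:area}
\operatorname{Leb}\{z:\dist(z,\Upsilon)\le r\}\le r^{\delta_0}.
\end{equation}

By a CPI from $w$ to $w'$ we mean the totally asymmetric one \cite{MSWperc}. It is an $\SLE^1_\kappa(\kappa-6)$ curve which traces each loop of $\Gamma$ that it meets and leaves it on its right. Erasing these loops gives the \emph{trunk}, an $\SLE_{\kappa'}(\kappa'-6)$ with $\kappa'=16/\kappa$. The law of the CPI is the same for two targets until it separates them. At a stopping time between loops, the unexplored components carry independent $\CLE$s. We need two further facts.

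\begin{enumerate}
\item[(C1)] Let $I,J$ be disjoint boundary arcs around $w,w'$. Given $\Gamma$, the trunk a.s.\ has positive probability of reaching $J$ before $\partial\D\setminus(I\cup J)$. This is \cite[Proposition 3.3]{Mil}, applied to a thin tube around an arc of $\Upsilon$ which meets no loop.
\item[(C2)] The trunk is obtained from a space-filling $\SLE_{\kappa'}$ in $\D$ by deleting time intervals \cite{IG4}. Fix $\lambda>0$. Off an event whose probability decays faster than any power of $r_0$, every segment of the space-filling curve with diameter $r\le r_0$ contains a ball of radius $r^{1+\lambda}$. This is \cite[Proposition A.2]{Mil}, with the rate given by its proof.
\end{enumerate}

\subsection{Liouville quantum gravity}

Run a CPI on a quantum disk, parameterized by the quantum natural time of its trunk. Let $L_t,R_t$ be the quantum lengths of the left and right boundary arcs from the tip to the target. The \emph{free process} is a pair of independent centered $(a-1)$-stable L\'evy processes with L\'evy measures
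\[
b|x|^{-a}\mathbf 1_{x<0}\,dx\qquad\text{and}\qquad b|x|^{-a}\big(\mathbf 1_{x<0}+2\cos(\pi a)\mathbf 1_{x>0}\big)\,dx .
\]
The constant $b>0$ only fixes the unit of time. The following is proved in \cite{MSW}.

\begin{enumerate}
\item[(Q1)] Up to a stopping time $t$ before the target is reached, $(L,R)$ has density
\[
\big((L_0+R_0)/(L_t+R_t)\big)^a
\]
with respect to the free process, on the event that both coordinates stay positive. Downward jumps correspond to components which are cut off, and upward jumps to loops. These components, the interiors of these loops, and the remaining domain are Jordan domains. Given the lengths, they are independent quantum disks. The measure $\mu$ is a constant times the limit as $\eps\to0$ of $\eps^\alpha$ times the counting measure of the loops of length at least $\eps$.
\end{enumerate}

By \cite[Lemma A.6]{Mil} there is $A>2$ such that a.s.\ every small ball $B(z,r)\subset\D$ has quantum area at least $r^A$. Let $E(r_0)$ be the event that this holds for all $r\le r_0$, and set $\beta=1/A$. Suppose that $U\subset\D$ is a random domain such that $(U,h|_U)$ is a quantum disk with boundary length $p\le p_0$.

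\begin{enumerate}
\item[(Q2)] Every arc of $\partial U$ of quantum length $x$ has diameter at most $\Lambda x^\beta$, where $\E[\Lambda^m;E(r_0)]\le C(m,r_0,p_0)$ for all $m$. This is the second part of \cite[Proposition 5.1]{Mil}, after scaling.
\item[(Q3)] Let $f:\D\to U$ be conformal, with $f(0)$ sampled from quantum area. Off an event of probability $O(r^c)$, every arc of $\partial\D$ of length $r$ has an image of quantum length at most $pr^c$. This is \cite[Lemma 6.3]{Mil}. The weighting by area in that lemma can be removed because the area has negative moments of all orders \cite{AG}.
\end{enumerate}
Together these bound the modulus of continuity of $f$ on $\partial\D$, and hence on $\ol\D$ by the Poisson formula. In particular $f$ is a.s.\ H\"older continuous, so $\partial U$ is conformally removable \cite{JS}.

\subsection{Boltzmann maps}

We refer to \cite{BC,Cur} for this material. Fix an admissible critical weight sequence with $q_k\sim Cg^{k-1}k^{-a}$. A \emph{Boltzmann map} of half-perimeter $p$ is a rooted bipartite planar map with an outer face of degree $2p$. Its probability is proportional to the product of $q_{\deg(F)/2}$ over the inner faces $F$. Let $W^{(p)}$ be the total weight, and put
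\[
\sw(p)=g^{p+1}W^{(p)},\qquad \nu(k-1)=g^{1-k}q_k\ \ (k\ge1),\qquad \nu(-k-1)=2\sw(k)\ \ (k\ge0).
\]
Then $\nu$ is a centered probability measure on $\mathbf Z$, and for some $b>0$,
\[
\sw(k)\sim bk^{-a},\qquad \nu(k)\sim2\cos(\pi a)\,bk^{-a}\qquad(k\to+\infty).
\]

To \emph{peel} an edge of the outer face is to delete it. This either merges an inner face of degree $2k$ with the outer face, or splits the map into two with half-perimeters $p_1+p_2=p-1$. The probabilities are
\begin{equation}\label{eq:peel}
\nu(k-1)\frac{\sw(p+k-1)}{\sw(p)}\qquad\text{and}\qquad\frac{\sw(p_1)\sw(p_2)}{\sw(p)} .
\end{equation}
The components which remain after several steps are the \emph{holes}. If each edge is chosen using only what has been revealed and independent randomness, the holes are independent Boltzmann maps given their perimeters.

The number of vertices divided by $p^\alpha$ converges in law and in mean to a variable $\xi$. This variable has full support in $(0,\infty)$, has negative moments of all orders, and satisfies $\p[\xi>x]=O(x^{-1-1/\alpha})$.

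\subsection{The stable carpet with boundary}

We divide half-perimeters by $n$, distances by $n^{1/2}$ and the counting measure by $n^\alpha$. We list the inner faces by decreasing length, and view each as a closed curve starting from an independent uniform corner. Convergence is in the Gromov--Hausdorff--Prokhorov sense, with uniform convergence of each curve. The boundary counts as a face. The next two statements are proved in Appendix~\ref{app:disk}.

\begin{proposition}\label{prop:disk}
If $p_n/n\to\ell>0$, the rescaled Boltzmann map of half-perimeter $p_n$ converges in law to a compact geodesic space $\CY_\ell=(Y,\fd,\mu)$. Its faces have positive diameter and their union is dense. Its measure is given by counting faces as in (Q1). For each $\zeta>0$, a.s.\ for all small $r$ and all $y\in Y$,
\begin{equation}\label{eq:vol}
r^{2\alpha+\zeta}\le\mu(B_\fd(y,r))\le r^{2\alpha-\zeta}.
\end{equation}
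Up to normalizing constants, the measure $\int\ell^{-2a}\operatorname{Law}(\CY_\ell)\,d\ell$ is obtained as follows. Take the stable carpet of \cite{CMR} with volume $v$ sampled from $v^{-2-1/\alpha}dv$, and choose a face as the boundary with weight equal to its length divided by $v$.
\end{proposition}

\begin{lemma}\label{lem:arc}
For each $m$, a given boundary arc of $\CY_\ell$ of length $x$ has diameter larger than $\lambda\sqrt x$ with probability at most $C_m\lambda^{-m}$, uniformly in $x\le\ell$.
\end{lemma}

\section{The homeomorphism}\label{sec:homeo}

In this section we couple $Y$ with $S=(\D,h,\Gamma)$ and construct a homeomorphism between $Y$ and $\Upsilon$. We include in $S$ a uniform marked point on the boundary and on each loop. We normalize the embedding using three equally spaced boundary points, the first being the marked one.

\subsection{The coupling and main statement}\label{sec:coupling}

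A \emph{run} in a quantum disk of boundary length $p$ is a CPI from the root to the antipodal point. It is stopped when $(L,R)$ leaves $[p/4,p]^2$, or at time $p^{a-1}$ if that is earlier. Its \emph{children} are the components which it cuts off and the final remaining domain. Each is rooted at the position of the tip when it is created. We perform a run in each child and iterate. This gives a tree of domains, which we also call holes. The hole $u$ has generation $|u|$ and perimeter $p_u$. Let $\CL$ record all of the length processes, and the position of the marked point on each discovered loop.

A discrete run peels the edge at the tip. It leaves a new face on its right, and after a split it continues in the hole containing the target. After each step the tip is shifted by an independent bounded number of edges, with mean chosen to cancel the drift of $L$. By \eqref{eq:peel}, the lengths have density $\sw(L_t+R_t)/\sw(L_0+R_0)$ with respect to a centered random walk. On the time scale $n^{a-1}$ this walk converges to the free process. The density is bounded up to the end of the run. By (Q1), the discrete tree of lengths therefore converges in law to $\CL$.

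We allow the first run to be exceptional. It may have any target and any compact box in $(0,\infty)^2$, and it may be stopped early at a fixed time or at a specified jump. This only changes constants below.

Pass to a subsequence along which the maps and their explorations converge jointly. Attach to each face of $Y$ an independent quantum disk with the same boundary length. These are the \emph{fillings}. Then sample $S$ and its runs from their conditional law given $\CL$ and given that the discovered loops surround the corresponding fillings. By (Q1), $S$ and its runs have the correct joint law.

\begin{proposition}\label{prop:homeo}
Almost surely there is a homeomorphism $\pi:Y\to\Upsilon$ which maps faces to loops and boundaries of holes to boundaries of holes, preserving their parameterizations. It maps the limit of the tips of each discrete run to the trunk of that run. Moreover, there is $\delta>0$ such that for all small $r$ and every $r$-separated set $\{y_i\}\subset Y$,
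\begin{equation}\label{eq:tame}
\sum_i\diam\big(\pi(\ol B_\fd(y_i,r))\big)^2\le r^\delta .
\end{equation}
\end{proposition}

We call a map which satisfies \eqref{eq:tame} \emph{tame}. To prove the proposition we cut both spaces into matching tiles, bound their sizes, and check that they meet in the same pattern. We first need to know that holes shrink.

\begin{lemma}\label{lem:tree}
For $q\in(\alpha,\alpha+1)$ there is $\theta<1$ such that $\E\sum_{|u|=k}p_u^q\le C\theta^k$. The same holds for the lengths of the loops discovered in generation $k$. The volume of a hole is the sum of the volumes of its children, and it is determined by the part of $\CL$ descending from that hole.
\end{lemma}

\begin{proof}
Comparing expected volumes shows that the children of a hole of perimeter $p$ satisfy $\E\sum p_u^\alpha\le p^\alpha$. The function $h^\uparrow(k)=2k4^{-k}\binom{2k}k$ is harmonic for $\nu$ on the positive integers \cite{BC}. By \eqref{eq:peel}, the sum of $h^\uparrow/\sw$ over the holes is a martingale. Since $h^\uparrow(k)/\sw(k)\sim ck^{\alpha+1}$, Fatou's lemma gives $\E\sum p_u^{\alpha+1}\le p^{\alpha+1}$. H\"older's inequality is strict here, so $\E\sum p_u^q\le\theta p^q$. By (Q1), the expected sum of the $q$th powers of the loop lengths in one run is $O(p^q)$.

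During a run, the expected number of vertices cut off in holes of half-perimeter at most $xn$ is
\[
O\Big(n^{a-1}\sum_{k\le xn}k^{\alpha-a}\Big)=O(x^{1/2}n^\alpha).
\]
So no volume is lost to microscopic holes. Given the first $k$ generations, the volume $v$ is a sum of independent terms $p_u^\alpha\xi_u$. Since $1<a/\alpha<1+1/\alpha<2$, the von Bahr--Esseen inequality gives
\[
\E\Big|v-\E[\xi]\sum_{|u|=k}p_u^\alpha\Big|^{a/\alpha}\le C\,\E\sum_{|u|=k}p_u^a\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{Tiles}

Fix a dyadic $\eps>0$. We divide each run into \emph{steps} by times $0=\sigma_0<\sigma_1<\cdots$. Here $\sigma_{i+1}$ is the first time after $\sigma_i$ at which one of the following happens:
\begin{itemize}
\item $L$ or $R$ has changed by at least $\eps$;
\item the holes cut off since $\sigma_i$ have total volume larger than $\eps^\alpha$;
\item the run ends.
\end{itemize}
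The remaining hole at time $\sigma_i$ is called a \emph{state}.

The \emph{tile} of a step is what is removed during $(\sigma_i,\sigma_{i+1})$. It covers a \emph{bottom arc} of the old state and replaces it by a \emph{top arc}. Both have length at most $4\eps$, and the rest of the boundary is \emph{retained}. In the plane, the tile is the closed region between these arcs. It consists of a segment of the trunk with the holes and loops attached to it. In the map, the tile consists of the vertices of the two arcs, the vertices of the holes cut off, and the endpoints of all edges peeled in the step, including the last one. The \emph{volume} of the tile is the total volume of these holes. It is at most $\eps^\alpha$.

Each step also creates, at its final time, at most two children of the run. Such a child is \emph{refined} if its volume exceeds $\eps^\alpha$, and then its own run is divided in the same way. Otherwise the child is itself declared a tile. We start by refining the whole disk.

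We carry out this construction in the map and pass to the limit for all dyadic $\eps$ at once. By Lemma~\ref{lem:tree}, the $\sigma_i$ are also stopping times for the continuum run, if it reveals each hole on cutting it off. So every tile has a version in $Y$ and a version in the plane. Every state is a stable carpet in the first picture and a quantum disk in the second.

\begin{lemma}\label{lem:tiles}
There is $c_1>0$ such that for each small $\zeta>0$, the following a.s.\ hold for all small dyadic $\eps$.
\begin{enumerate}[(i)]
\item Every tile $X$ has $\diam_\fd(X)\le\eps^{1/2-C\zeta}$ and $\diam(X)\le\eps^{\beta/2}$.
\item Every ball in $Y$ of radius $10\eps^{1/2}$ meets at most $\eps^{-C\zeta}$ tiles.
\item $\sum_X\diam(X)^2\le\eps^{c_1-C\zeta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work on $E(r_0)$ and on the event that all perimeters and loop lengths are at most $p_0$. Every statement below about all small $\eps$ follows from a union bound and the Borel--Cantelli lemma.

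\emph{Step 1. The number of steps.} A hole of perimeter $p$ has volume larger than $\eps^\alpha$ with probability $O((p/\eps)^a)$. By Lemma~\ref{lem:tree} there is $K$ such that all refined holes have perimeter at least $\eps^K$ and generation at most $K\log(1/\eps)$. The expected number of holes of perimeter at least $\eps^K$ is polynomial in $1/\eps$.

Consider a run in a hole of perimeter $p$, and let $s=\min(\eps,p)$. With probability bounded below, the free process stays within $s/8$ of its starting point for time $s^{a-1}$ while cutting off a total volume in $[s^\alpha/2,s^\alpha]$. By (Q1), each step thus has conditional probability at least $c$ of being the last of its run or of having volume at least $\eps^\alpha/2$. The expected number of steps in the run is therefore $O(1+p^\alpha\eps^{-\alpha})$. Also, for small $\eps$, any $\eps^{-\zeta}$ consecutive steps of a refined run include one of volume at least $\eps^\alpha/2$.

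\emph{Step 2. Proof of (i).} Apply Lemma~\ref{lem:arc} and (Q2) to all holes, and to all states in runs of perimeter at least $\eps^K$. Lemma~\ref{lem:tree} makes the bounds summable over the small holes. We find that each of their boundary arcs of length at most $\eps^{1-\zeta}$ has $\fd$-diameter at most $\eps^{1/2-\zeta}$ and Euclidean diameter at most $\eps^{2\beta/3}$. Since $\xi$ has all negative moments, every hole of volume at most $\eps^\alpha$ has perimeter at most $\eps^{1-\zeta}$.

The boundary of each tile is thus a connected union of a bounded number of such arcs. In the plane the tile is enclosed by its boundary. In $Y$, suppose that a point of the tile is at distance $\rho$ from this boundary. The open ball of radius $\rho$ around it lies in the tile and has measure at most $\eps^\alpha$. By \eqref{eq:vol}, $\rho\le\eps^{1/2-C\zeta}$.

\emph{Step 3. Proof of (ii).} Call a tile \emph{heavy} if its volume is at least $\eps^{\alpha+\zeta}/3$. Call a refined run \emph{short} if it has at most $\eps^{-\zeta}$ steps. We charge every tile to a heavy one. A child which is itself a tile is charged together with the step that created it.

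In a run which is not short, charge each step to a heavy step at most $\eps^{-\zeta}$ steps away. A short run without a refined child shares a volume of at least $\eps^\alpha$ among at most $3\eps^{-\zeta}$ tiles, so one of them is heavy. From any short run we can therefore descend through refined children until we reach either such a heavy tile or a run which is not short. In the second case we take a heavy tile among its first $\eps^{-\zeta}$ steps. We charge all tiles of the original short run to the tile so found.

There are at most $K\log(1/\eps)$ generations. So each heavy tile is charged at most $\eps^{-C\zeta}$ times. Each tile is joined to its heavy tile by a chain of at most $\eps^{-C\zeta}$ tiles, in which consecutive ones share a tip. By (i), the heavy tiles charged by the tiles meeting our ball lie in a ball of radius $\eps^{1/2-C\zeta}$. Their volumes come from disjoint holes. By \eqref{eq:vol} there are at most $\eps^{-C\zeta}$ of them, which proves (ii). In particular there are at most $\eps^{-\alpha-C\zeta}$ tiles in all.

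\emph{Step 4. A distortion estimate.} Consider all holes and all loop interiors. By (Q2) and Lemma~\ref{lem:tree}, there is $K_1$ such that those of boundary length less than $\eps^{K_1}$ have diameter at most $\eps^2$. The others are polynomially many. By (Q2) and (Q3), there is $K_2$ such that their uniformizing maps $f$ satisfy
\[
|f(z)-f(z')|\le\eps^2\qquad\text{whenever }|z-z'|\le\eps^{K_2}.
\]
Let $Z\subset\ol\D$ be a continuum with $d=\diam f(Z)\ge10\eps^2$. We claim that there is a ball $B(z,s)$ such that
\begin{equation}\label{eq:whitney}
c\eps^{K_2}\le s\le\min\Big(\diam Z,\frac{1-|z|}2\Big),\quad \dist(z,Z)\le Cs,\quad \frac{cd}{\log(1/\eps)}\le s|f'(z)|\le Cd .
\end{equation}
If $\dist(Z,\partial\D)\ge4\diam Z$, this is Koebe's theorem. Otherwise, join each point of $Z$ radially to a circle whose distance from $\partial\D$ is comparable to $\diam Z$. The part of such a segment within $\eps^{K_2}$ of $\partial\D$ has an image of diameter at most $\eps^2$. So any two points of $Z$ are connected, up to this error, by $O(\log(1/\eps))$ Whitney balls. One of these balls satisfies the lower bound. The upper bound holds because the harmonic measure of $Z$ seen from $z$ is bounded below.

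\emph{Step 5. Proof of (iii).} Taking $Z=\ol\D$, we see that each hole or loop of diameter $d\ge10\eps^2$ contains a ball of radius $cd/\log(1/\eps)$. This ball lies within distance $d$ of $\Upsilon$.

Next let $f$ uniformize a refined hole, and let $f(Z)$ be the trunk segment of one of its steps, with $d\ge10\eps^2$. Take $B(z,s)$ as in \eqref{eq:whitney}. Some subsegment of $Z$ of diameter $s$ lies within $Cs$ of $z$. Follow the space-filling curve of (C2) from the start of this subsegment until it has moved a distance $\eps^\zeta s$. By (C2) with $\lambda=\zeta/(K_2+1)$, it fills a ball of radius $\eps^{2\zeta}s$. The center of this ball is at hyperbolic distance $O(\zeta\log(1/\eps))$ from $z$. By the distortion theorem and \eqref{eq:whitney}, its image contains a ball of radius $\eps^{C\zeta}d$ which lies within $\eps^{-C\zeta}d$ of $\Upsilon$. Different steps of the run use disjoint time intervals of the space-filling curve, so these balls are disjoint. Different runs of one generation lie in disjoint holes.

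The diameter of the tile of a step is at most that of its trunk segment plus twice that of its largest hole or loop. The holes and loops of different tiles are disjoint. Summing over the generations and using (i),
\[
\sum_X\diam(X)^2\le\eps^{-C\zeta}\operatorname{Leb}\{z:\dist(z,\Upsilon)\le\eps^{\beta/2-C\zeta}\}+C\eps^{4-\alpha-C\zeta}.
\]
Now (iii) follows from \eqref{eq:area}.
\end{proof}

\subsection{Proof of the main statement}

\begin{lemma}\label{lem:adj}
\begin{enumerate}[(i)]
\item Two tiles which meet in the plane also meet in $Y$.
\item Let $y,y'\in Y$ lie in tiles $X,X'$. There is a chain of tiles from $X$ to $X'$, each meeting $\ol B_\fd(y,\fd(y,y'))$, in which consecutive tiles meet in the plane.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of each state is parameterized by length in both pictures. The length processes determine which arcs are retained, which form bottoms and tops, and which two points are joined by a final split. These data are therefore the same in the two pictures.

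(i) Let $z$ be a common point of the planar tiles $X$ and $X'$. Let $G$ be the last state from which both descend. One of them, say $X'$, descends from a hole $G'$ left by the step in $G$. The other is disjoint from the open set $G'$, so $z\in\partial G'$. Then $z$ stays on the boundary of every state between $G'$ and $X'$. These boundaries are Jordan curves, so $z$ has a single coordinate on each, and it lies in the retained arc at each step. All of these coordinates give the same point of $Y$, and this point lies in $X'$.

If $X$ is the tile of the step in $G$, then $z$ lies on its top arc or at the tip, so the same point of $Y$ lies in $X$. Otherwise $X$ descends from the second hole left by that step. Then $z$ is the tip, and we follow it down to $X$ in the same way.

(ii) Take discrete geodesics between vertices of $X$ and $X'$ which converge to $y$ and $y'$. Every edge of the map has both endpoints in one tile. Suppose that a vertex lies in a tile without being cut off there. Then it has a corner on the top arc or at the tip. This corner is retained until it enters the bottom arc of a later tile, or the boundary of a child which is a tile. Continuing, we reach the tile in which the vertex is cut off.

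So any two tiles containing a given vertex are linked by tiles containing it, with consecutive ones glued at a boundary point. This gives a chain from $X$ to $X'$ along the geodesic. Pass to a subsequence along which the chain is constant. The gluing relations are closed, so they hold in the limit, and hence in the plane.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:homeo}]
Faces and loops have positive diameter. By Lemma~\ref{lem:tiles}(i), each is discovered at the end of some step once $\eps$ is small. This matches faces with loops and defines $\pi$ on the union of the faces. For every $\eps$, each point $y$ of a face lies in a tile whose planar version contains $\pi(y)$.

Suppose that $y\in X$, $y'\in X'$ and $\fd(y,y')\le\eps^{1/2}$. By Lemmas~\ref{lem:tiles} and~\ref{lem:adj}(ii), the planar versions of $X$ and $X'$ are within distance $\eps^{\beta/2-C\zeta}$ of each other. So $\pi$ is well defined and uniformly continuous. Conversely, for fixed $\eps$, two sufficiently close points of $\Upsilon$ can only lie in tiles which meet in the plane. By Lemma~\ref{lem:adj}(i), $\pi^{-1}$ is uniformly continuous. Faces and loops are dense, so $\pi$ extends to a homeomorphism. It maps each tile to within $o(1)$ of its planar version. This gives the assertions about holes and tips.

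Finally choose $\eps$ with $\eps^{1/2}/2\le r\le\eps^{1/2}$. By Lemma~\ref{lem:adj}(ii), the diameter of $\pi(\ol B_\fd(y_i,r))$ is at most the sum of the diameters of the tiles which meet $B_\fd(y_i,10r)$. There are at most $\eps^{-C\zeta}$ of them. By \eqref{eq:vol}, each tile is used for at most $\eps^{-C\zeta}$ values of $i$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:tiles}(iii) bound the sum in \eqref{eq:tame} by $\eps^{c_1-C\zeta}$. It remains to take $\zeta$ small.
\end{proof}

\section{Rigidity and the Markov property}\label{sec:rigid}

We now show that tameness characterizes the embedding. We then use this to transfer the Markov property of peeling to the embedded surface.

\subsection{Uniqueness of the embedding}

\begin{lemma}\label{lem:acl}
Let $\phi$ be a homeomorphism between planar open sets which is holomorphic off a relatively closed set $N$. Suppose that each compact subset of $N$ has finite covers by compact sets $N_i\subset N$ for which
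\[
\sum_i\big(\diam(N_i)^2+\diam(\phi(N_i))^2\big)
\]
is arbitrarily small. Then $\phi$ is conformal.
\end{lemma}

\begin{proof}
The set $N$ has zero area. Since $\phi$ is injective, $\phi'\mathbf 1_{N^c}$ is locally in $L^2$. Fix a closed rectangle in the domain, and such a cover of its intersection with $N$. Let $e(t)$ be the sum of $\diam\phi(N_i)$ over those $N_i$ which meet the horizontal line at height $t$.

Move along a segment $[z,z']$ of this line. On reaching a point of some $N_i$ not used before, jump to the last point of the segment in $N_i$. This gives
\[
|\phi(z')-\phi(z)|\le\int_{[z,z']\setminus N}|\phi'|+e(t).
\]
Moreover $\int e(t)\,dt\le\sum_i\diam(N_i)\diam(\phi(N_i))$, which is arbitrarily small. By Fatou's lemma, $\phi$ is absolutely continuous on almost every horizontal line. The same holds for vertical lines. Hence $\phi\in W^{1,2}_{\rm loc}$ and $\bar\partial\phi=0$ almost everywhere. Weyl's lemma completes the proof.
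\end{proof}

\begin{proposition}\label{prop:rigid}
Consider two couplings as in Section~\ref{sec:coupling}, defined on one probability space with arbitrary joint law. Suppose that open subsets of their filled stable carpets are identified by a homeomorphism which is a local isometry of the carpets and respects the fillings. Then the induced map $\phi$ between the two embeddings is an isomorphism of quantum surfaces. In particular, $S$ is a measurable function of $Y$ and its fillings, and this function does not depend on the exploration or on the subsequence.
\end{proposition}

\begin{proof}
The map $\phi$ is a homeomorphism which is conformal inside the loops. Cover a compact part of the carpet by small metric balls centered on a maximal $r$-separated set. Both embeddings are tame, so Lemma~\ref{lem:acl} shows that $\phi$ is conformal.

After the LQG change of coordinates, the two fields differ by a distribution supported on the carpet. This distribution lies in $H^{-s}_{\rm loc}$ for every $s>0$. By \eqref{eq:area}, there are cutoff functions equal to $1$ near the carpet whose $H^s$ norm tends to $0$ when $s$ is small. So the difference vanishes. For the last assertion, take two couplings which are conditionally independent given $Y$ and its fillings.
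\end{proof}

From now on we use $\pi$ to regard $\fd$ as a metric on $\Upsilon$.

\subsection{The Markov property}

Consider any peeling exploration of the discrete map $M$. Let $H$ be a rooted hole, selected using what has been revealed. Form a second map $M^0$ by replacing $H$ with an independent Boltzmann map of the same perimeter. Pass to a joint subsequential limit, and work on the event that the limiting perimeter of $H$ is positive. We obtain spaces $Y$ and $Y_H$, and a $1$-Lipschitz map $\iota:Y_H\to Y$ which is a local isometry off $\partial Y_H$. We obtain $Y^0$ and $\iota^0$ in the same way.

The \emph{outside data} $\CO$ consist of $Y^0$, $\iota^0$, the fillings of the faces not inside $H$, and the limits of any further functions of the exploration and the other holes. By Proposition~\ref{prop:disk}, given $\CO$ the space $Y_H$ is a stable carpet with boundary. Section~\ref{sec:homeo} applies conditionally on $\CO$. It gives a surface $S_H=(\D,h_H,\Gamma_H)$ and a map $\pi_H$, and a discrete run started in $H$ becomes a CPI of $\Gamma_H$.

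By Proposition~\ref{prop:rigid}, the map $\pi\circ\iota\circ\pi_H^{-1}$ extends through the fillings to a conformal map $f:\D\to U$. It is continuous on $\ol\D$ and identifies $S_H$ with the restriction of $S$ to $U$. We call $H$ \emph{admissible} if $f$ is a.s.\ injective on $\partial\D$.

\begin{proposition}\label{prop:markov}
If $H$ is admissible, then $\CO$ and $h_H$ a.s.\ determine $f$, the field $h$, and the loops outside $U$. Consequently:
\begin{enumerate}[(i)]
\item given $(\CO,h_H)$, the loops in $U$ form a $\CLE_\kappa$ in $U$, and a run started in $H$ is a CPI of them;
\item $(\CO,S_H)$ determines $S$, and the conditional law of the metric of $Y_H$ given $(\CO,S_H)$ depends only on $S_H$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. The outside is determined topologically.} Let $Y_{\rm out}$ be the set of limits of vertices which lie outside $H$ or on its boundary. Call $\iota(\partial Y_H)$ the \emph{seam}. These vertices also belong to $M^0$. We claim that this correspondence converges to a homeomorphism $Y_{\rm out}\to Y^0_{\rm out}$. Off the seam it is a local isometry.

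Suppose that two sequences of such vertices converge to the same point of the seam in $Y$. A shortest path from either vertex to $H$ has length $o(n^{1/2})$ and is also present in $M^0$. Since $\iota$ is injective on $\partial Y_H$, the boundary corners at the ends of these paths have the same limiting coordinate. So the two sequences also have the same limit in $Y^0$. The roles of $Y$ and $Y^0$ are symmetric, which proves the claim. The homeomorphism respects the parameterizations of the faces and of the seam.

\emph{Step 2. Resampling.} Take two samples of everything which are conditionally independent given $(\CO,h_H)$. Mark the second with a tilde. Define $\phi:\ol\D\to\ol\D$ to be $\wt f\circ f^{-1}$ on $\ol U$. Off $U$, define it using Step 1 and the common fillings. The two definitions agree on $\partial U$, because $h_H$ determines the length parameterization of $\partial\D$. So $\phi$ is a homeomorphism.

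It is conformal on $U$, and it is conformal off $\ol U$ by Proposition~\ref{prop:rigid}. The set $\partial U$ is removable by (Q2) and (Q3). Hence $\phi$ is conformal. It fixes the three normalizing points, so it is the identity. The two fields agree inside every loop outside $U$ and on $U$. They therefore agree everywhere, as in the proof of Proposition~\ref{prop:rigid}. This proves the first assertion. Statements (i) and (ii) follow from the conditional law of $(Y_H,S_H)$ and the run given $\CO$.
\end{proof}

We use two kinds of exploration. The first is a run. The second explores the open ball of radius $r$ around a point of an already discovered face. It peels the edges which have an endpoint in the ball, in order of distance from the center. Centers will have rational coordinates on their faces. We only use radii $r$ which a.s.\ differ from the distance between any such center and any face. This excludes at most countably many values of $r$.

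\begin{lemma}\label{lem:admissible}
The holes left by a finite sequence of balls, followed by a finite sequence of runs, are admissible.
\end{lemma}

\begin{proof}
First consider the balls. Let $N$ be the union of the open balls, the closed interiors of the loops which meet them, and the complement of $\D$. By the choice of $r$, these are exactly the loops which have been discovered. So $U\cap N=\emptyset$ and $\partial U\subset\ol N$.

Suppose that $f$ maps two points of $\partial\D$ to the same point $z$. The image of the chord between them is a Jordan curve in $U\cup\{z\}$. A conformal map is not constant on any boundary arc, so each side of this curve meets $\partial U$, and hence meets $N$. But $z$ lies in none of the open balls. Each center lies on a previously discovered face, and removing a point does not disconnect a closed Jordan domain. Thus $N\setminus\{z\}$ is connected, which is a contradiction.

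By (Q1) and Proposition~\ref{prop:homeo}, the children of a run in an admissible hole are again admissible.
\end{proof}

\section{Conditional independence}\label{sec:indep}

A \emph{patch} is a connected component of the intersection of $\Upsilon$ with a finite union of open balls with rational centers and radii. The patches can be enumerated measurably in terms of $S$. We write $\fd^O$ for the internal metric of $\fd$ on $O$. The aim of this section is the following.

\begin{proposition}\label{prop:indep}
Almost surely, for any two patches $O_1,O_2$ with disjoint closures, $\fd^{O_1}$ and $\fd^{O_2}$ are conditionally independent given $S$.
\end{proposition}

We need to know that a CPI does not feel distant parts of the domain. Let $\Gamma$ be a $\CLE_\kappa$ in a simply connected domain $U$. Let $V\subset U$ be simply connected and agree with $U$ near a boundary point $w$. Remove from $V$ the closure of the union of the interiors of all loops not contained in $V$. Let $V^*$ be the component of what is left which has $w$ on its boundary. Given $V^*$, the loops in $V^*$ form a $\CLE_\kappa$ \cite{SW}. Let $I$ be the maximal arc of $\partial U\cap\partial V^*$ around $w$.

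\begin{lemma}\label{lem:restr}
Run a CPI in $U$ from $w$ to a target outside $I$, and stop it when its trunk first hits $\partial V^*\setminus I$. Given $\Gamma$, it has the law of a CPI of the loops in $V^*$, stopped in the same way.
\end{lemma}

The proof is in Appendix~\ref{app:restr}.

Several choices below depend on $S$. Each is made from a countable list of options which can be described using the peeling exploration alone. Examples are the $k$th largest discovered face, a rational point on it, and a specified jump of a run. Proposition~\ref{prop:markov} applies to each option, and its conditioning $(\CO,S_H)$ determines $S$. Its conclusions given $(\CO,S_H)$ therefore remain valid on the event that this option is selected.

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
\emph{Step 1. Changing the boundary face.} We first reduce to the case in which both patches meet $\partial\D$. Since $\Upsilon$ is a Sierpi\'nski carpet, there is an arc in $\Upsilon$ from $\ol O_1$ to $\ol O_2$ which runs along part of a face $F$ disjoint from both. We can therefore enlarge $O_1$ and $O_2$ so that both meet $F$ and their closures are still disjoint.

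By scaling, we may randomize $\ell$. Fill the outer face of $Y$ with an independent quantum disk and declare $F$ to be the boundary. By Proposition~\ref{prop:disk}, the result is a stable carpet with boundary, weighted by a function of the face lengths. Let $S'$ be its surface. By Proposition~\ref{prop:rigid}, $S$ and $S'$ agree on their common part.

The surface $S$ and the outer filling determine $S'$. Indeed, two conditionally independent samples of $S'$ are related by a homeomorphism which is conformal off one $\CLE$ loop, and that loop is removable. Symmetrically, $S'$ and the filling of $F$ determine $S$. The extra filling is independent of the metric in each case. So $\fd$ has the same conditional law given $S$ as given $S'$. Our enlarged sets lie in patches of $S'$ with disjoint closures, and both meet its boundary. This completes the reduction.

\emph{Step 2. A separating chain.} Only finitely many loops meet both $\ol O_1$ and $\ol O_2$. Collapse the closed interior of every other loop to a point. By Moore's theorem the quotient of $\ol\D$ is a closed disk, in which $\ol O_1$ and $\ol O_2$ are disjoint continua meeting the boundary. Separate them by a crosscut which avoids the countably many collapsed points and crosses the remaining loops finitely many times.

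Its parts outside these loops lift to disjoint arcs $\omega_1,\dots,\omega_m$ in $\Upsilon$, which meet faces only at their endpoints. The arc $\omega_1$ starts on $\partial\D$, the arc $\omega_m$ ends there, and $\omega_{j+1}$ starts on the face where $\omega_j$ ends.

Choose thin rational polygonal neighborhoods $V_j$ of the $\omega_j$. Their closures should be disjoint from each other and from $\ol O_1\cup\ol O_2$. Choose a point $w_j$ with rational coordinate on the face where $\omega_j$ starts, close to that starting point. The domain $V_j^*$, formed from $V_j\cap\D$ as above, has on its boundary an arc $I_j$ around $w_j$ and an arc $J_j$ around the end of $\omega_j$. If $V_j$ is thin enough, any curve in $\ol{V_j^*}$ from $I_j$ to $J_j$ can replace $\omega_j$ in the crosscut.

Let $Q_j$ be the conditional law given $\Gamma$ of the trunk of a CPI in $V_j^*$ from $w_j$, stopped on hitting $\partial V_j^*\setminus I_j$. Say that the trunk \emph{succeeds} if it ends in $J_j$. By (C1), success has positive $Q_j$-probability.

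Now explore the map by successive runs. The $j$th starts at $w_j$, has a target outside $I_j$, and is stopped in this way. It is performed only if the earlier runs succeeded. A successful run is stopped at a jump, so the remark before the proof applies. Let $\eta_1,\dots,\eta_m$ be the limiting trunks, and let $G$ be the event that all of them succeed.

\emph{Step 3. The chain is independent of the two metrics.} We claim that
\begin{equation}\label{eq:chain}
\p\big[(\eta_j)\in\cdot\,,\ G\ \big|\ S,\fd^{O_1},\fd^{O_2}\big]=\bigotimes_{j=1}^mQ_j(\,\cdot\,,\ \text{success}).
\end{equation}

To see this, explore the same map in a different order, beginning with balls of a small radius $r$. At each stage choose a center in $O_1\cup O_2$ which is a rational point of a discovered face and is at distance at least $r/2$ from the previous centers. By compactness this stops after finitely many stages. The open balls then cover $O_1\cup O_2$. Otherwise, by connectedness, some point of $O_1\cup O_2$ would be at distance strictly between $r/2$ and $r$ from the set of centers. A nearby rational point of a face would then be available as a further center. So the explored data and $S$ determine $\fd^{O_1}$ and $\fd^{O_2}$.

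Let $G_r$ be the event that the closed balls avoid every $\ol{V_j}$. It is determined by $S$ and the explored data, and its probability tends to $1$ as $r\to0$. On $G_r$, perform the runs from $w_1,\dots,w_m$ in the remaining holes, using the same shift variables as in Step 2. Before its stopping time, the $j$th run meets nothing which has been explored in one procedure but not in the other. Its limiting trunk is therefore again $\eta_j$.

The hole $U$ in which this run takes place is admissible by Lemma~\ref{lem:admissible}. Forming $V_j^*$ from $V_j\cap U$ gives the same domain as before. By Proposition~\ref{prop:markov}(i) and Lemma~\ref{lem:restr}, the conditional law of $\eta_j$ given $S$, the balls and $\eta_1,\dots,\eta_{j-1}$ is $Q_j$. Letting $r\to0$ proves \eqref{eq:chain}.

\emph{Step 4. Conclusion.} Return to the exploration of Step 2 and work on $G$. Each $O_i$ is connected and stays at positive distance from the peeled edges. So it lies in a single hole, and $\fd^{O_i}$ is determined by the metric of that hole. The trunks and the faces between them separate $O_1$ from $O_2$, so the two holes are different.

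Apply Proposition~\ref{prop:markov}(ii) to the hole containing $O_1$. The outside data include $\fd^{O_2}$ and the trunks. It follows that, on $G$, the metrics $\fd^{O_1}$ and $\fd^{O_2}$ are conditionally independent given $S$ and $(\eta_j)$. By \eqref{eq:chain}, this further conditioning does not change their joint law given $S$. Since $\p[G\,|\,S]>0$, the proposition follows.
\end{proof}

\section{Measurability of the metric}\label{sec:meas}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that $S$ determines $\fd$. Condition on $S$ throughout. Fix distinct $x,y\in\Upsilon$ and let $T=\fd(x,y)$. Let $B_t$ and $B'_s$ be the closed $\fd$-balls around $x$ and $y$. Write $\mathbf B_t=(B_u)_{u\le t}$.

For a patch $O\ni x$, the event $\{B_t\subset O\}$ is determined by $\fd^O$, and so is $\mathbf B_t$ on this event. The same holds for $B'_s$. Any two disjoint continua lie in patches with disjoint closures, and there are countably many patches. By Proposition~\ref{prop:indep}, the law of $(\mathbf B_t,B'_s)$ therefore agrees with the product of its marginals on the event $\{B_t\cap B'_s=\emptyset\}$. As $\fd$ is geodesic, this event is $\{T>t+s\}$.

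Let $\fd'$ be an independent copy of $\fd$, and let $\E'$ denote expectation over $\fd'$. We have shown that, given $\mathbf B_t$, the variable $(T-t)_+$ has the law of $\fd'(y,B_t)$. Hence for $0\le t\le K$,
\[
M_t:=\E[T\wedge K\,|\,\mathbf B_t]=T\wedge t+\E'\big[\fd'(y,B_t)\wedge(K-t)\big].
\]
The first term on the right is continuous and non-decreasing in $t$. The balls grow continuously in the Hausdorff distance and $\fd'$ is continuous, so the second term is continuous and non-increasing. Thus $M$ is a continuous martingale of finite variation, and it is constant. This gives $T\wedge K=M_K=M_0=\E[T\wedge K]$.

So $T$ is a.s.\ constant given $S$. Applying this to a countable dense set of pairs shows that $\fd$ is a function of $S$. The marked points are uniform, and are conditionally independent of the metric given the unmarked surface. So the function does not depend on them. This proves (i).

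Statements (ii) and (iii) follow from Propositions~\ref{prop:disk} and~\ref{prop:homeo}. The measures agree because both are given by counting loops.

For (iv), multiply all lengths by $\lambda$ and all distances by $\lambda^{1/2}$, and add $(2/\gamma)\log\lambda$ to the field. This turns the coupling for $\ell$ into a coupling for $\lambda\ell$, and the embedding is still tame. The argument of Proposition~\ref{prop:rigid} shows that it is the coupling constructed above. Taking $\lambda=e^{\gamma c/2}$ gives (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
This is the last assertion of Proposition~\ref{prop:rigid}, since the fillings are the surfaces surrounded by the loops.
\end{proof}

\appendix

\section{Maps with a boundary}\label{app:disk}

Bias the Boltzmann map by its number $V$ of vertices and mark a uniform vertex. The resulting pointed map of half-perimeter $p$ is coded by $p$ independent labelled mobiles and an independent bridge \cite{BDG}. The roots of the mobiles are boundary vertices. The labels give the distances to the marked vertex up to a shift, and the bridge gives the labels along the boundary. The distance between two vertices is at most $2$ plus the sum of their labels minus twice the minimal label in a contour interval joining them. We call this the label bound.

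\begin{proof}[Proof of Proposition~\ref{prop:disk}]
We use the re-rooting argument of Le Gall \cite{LG}. By \cite[Theorem 1]{LGM}, the coding functions of the pointed maps converge to a pair $(X,Z)$. Here $X$ is an $\alpha$-stable process with no negative jumps, run from $\ell$ until it hits $0$, with its initial value treated as a jump. The process $Z$ is the label process. Let $D^*$ be the largest pseudometric which satisfies the limiting label bound and vanishes on the pairs identified in the looptree of $X$.

The label bound gives tightness. Any subsequential limit $D$ satisfies $D\le D^*$, and the distance from the marked point is $Z-\min Z$. Let $t,t'$ be independent uniform times. The marked vertex is uniform, so $D(t,t')$ has the law of $Z_t-\min Z$. Hence $D=D^*$ if and only if $D^*(t,t')$ also has this law. This condition does not involve the sequence $(p_n)$. By scaling, it does not involve $\ell$ either.

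For maps without boundary, the convergence in \cite[Theorem 1.1]{CMR} is proved jointly with the coding functions, in the form $D=D^*$. Re-rooting such a map on a macroscopic face gives a Boltzmann map with a boundary of random length. This only shifts the coding cyclically. So the condition holds for almost every $\ell$, and hence for every $\ell$.

Faces correspond to jumps of $X$, and their corners to first passage times after these jumps. The times at which $X$ returns to a given level are identified by $D^*$. So the face curves converge uniformly. The convergence in mean of $V/p^\alpha$ allows us to remove the bias by $V$.

The description of the mixture over $\ell$ follows by comparing two decompositions of the Boltzmann measure on rooted maps. The maps whose root face has half-degree $p$ have mass $q_pW^{(p)}\sim cp^{-2a}$. Those with $N$ vertices have mass asymptotic to $cN^{-2-1/\alpha}$.

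The density of the faces and the formula for $\mu$ follow from the Poisson structure of the jumps of $X$. Faces have positive diameter because their labels are Brownian bridges. The bounds \eqref{eq:vol} are the uniform estimates on ball volumes which are proved in \cite{CMR} in the course of showing that $D=D^*$. They pass to almost every $\ell$ by re-rooting, and to every $\ell$ by scaling.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:arc}]
We go around the deep mobiles one at a time, as is done for Brownian disks in \cite{GMglue}. Call a mobile \emph{deep} if one of its labels is at least $r$ below that of its root. Tightness for $p$ of order $r^2$ shows that a mobile is deep with probability $O(r^{-2})$.

A boundary arc with $2s$ edges carries at most $2s$ mobiles. Suppose that the bridge oscillates by at most $r$ on this arc and that fewer than $m$ of its mobiles are deep. Applying the label bound between consecutive deep mobiles shows that the arc has diameter at most $Cmr$.

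The unpointed law has density $\E_p[V]/V$ with respect to the pointed law, where $\E_p$ is the unpointed expectation. The bridge is independent of $V$. For any $m$ given mobiles, $V$ is at least the vertex count for the other $p-m$ mobiles. The inverse of that count has mean $1/\E_{p-m}[V]$, and $\E_p[V]/\E_{p-m}[V]\le C_m$. So the unpointed probability that the diameter exceeds $Cmr$ is at most
\[
Ce^{-cr^2/s}+C_m(s/r^2)^m .
\]
Passing to the limit proves the lemma.
\end{proof}

\section{The restriction property of CPIs}\label{app:restr}

\begin{proof}[Proof of Lemma~\ref{lem:restr}]
Let $P_U$ be the law of the full curve $\eta$, including its loops. Recall that $\Gamma$ consists of the outer boundaries of the outermost clusters of a Brownian loop soup \cite{SW}. Let $\Lambda(\eta,N)$ be the expected number of loops of this soup in $U$ which hit both $\eta$ and $N$.

\emph{Step 1. Changing the domain.} Let $U'\subset U$ be simply connected and agree with $U$ along an arc $I'$ around $w$. Stop $\eta$ at a time between loops. We claim that
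\begin{equation}\label{eq:rn}
P_{U'}(d\eta)=e^{\Lambda(\eta,U\setminus U')}P_U(d\eta)
\end{equation}
on the event that $\eta$ stays away from $\partial U'\setminus I'$.

Map $U$ to the upper half-plane and put $\rho=\kappa-6$. Let $W$ be the driving function and $O$ the force point. Their law is characterized by two facts \cite{She}. The process $X=(O-W)/\sqrt\kappa$ is a reflecting Bessel process of dimension $3-8/\kappa$. The process $Z=W+\rho O/2$ is $-\sqrt\kappa$ times the Brownian motion which drives $X^2$.

Let $\psi_t$ be the conformal map which relates the Loewner chain of $\eta$ in $U$ to its Loewner chain in $U'$. Set
\[
M_t=\left(\frac{\psi_t'(W_t)\psi_t'(O_t)(W_t-O_t)^2}{(\psi_t(W_t)-\psi_t(O_t))^2}\right)^{(6-\kappa)/(2\kappa)}e^{\Lambda(\eta[0,t],U\setminus U')}.
\]
While $X>0$, the curve is a chordal $\SLE_\kappa$ aimed at the force point. On these intervals $M$ is a local martingale, and weighting by $M$ gives the corresponding curve in $U'$ \cite{LSW,LW,Dub}. We must check that no further term arises on $\{X=0\}$, where $W$ and $O$ are defined by principal values.

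Let $F(t,z,x)$ be smooth in $(z,x)$ and $C^1$ in $t$, with $\partial_xF(t,z,0)=0$. As a function of $x^2$ it is $C^1$, with second derivative $O(1/x)$. The quadratic variation of $X^2$ is $4X^2dt$. By approximation, It\^o's formula applies to $F(t,Z_t,X_t)$, with no term carried by $\{X=0\}$.

Write $W$ and $O$ as linear functions of $(Z,X)$. The condition $\partial_xF(t,z,0)=0$ holds for each of
\[
M_t,\qquad (\psi_t(O_t)-\psi_t(W_t))^2,\qquad \psi_t(W_t)+\tfrac\rho2\psi_t(O_t).
\]
For the first, the ratio in $M$ is $1+O(X^2)$. The second vanishes to second order. For the third, the derivative at $X=0$ is $\psi_t'$ times the derivative of $Z$ at fixed $Z$, which is $0$.

So $M$ is a local martingale. Under the weighted law, the time-changed pair $(\psi_t(W_t),\psi_t(O_t))$ satisfies the two characterizing facts. Between loops we have $X=0$ and $M=e^\Lambda$. After localization this proves \eqref{eq:rn}.

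\emph{Step 2. Adding the loop soup.} Let $\Xi$ consist of the Brownian loops whose clusters are not contained in $V$. It determines $V^*$. Write $P^{\rm soup}_U$ for its law.

Stop $\eta$ between loops and inside $V$. Given $\eta$, the remaining $\CLE$ can be generated by a soup in the unexplored components. Let $P^{\rm soup}_{U\setminus\eta}$ be the law of $\Xi$ for this soup. Adding independent Brownian loops which hit $\eta$ recovers a soup in $U$, as far as $\Xi$ is concerned. On the event $\eta\subset V^*\cup I$, the collection $\Xi$ is unchanged exactly when none of the added loops hits $U\setminus V^*$. So on this event,
\[
P^{\rm soup}_{U\setminus\eta}(d\Xi)=e^{\Lambda(\eta,U\setminus V^*)}P^{\rm soup}_U(d\Xi).
\]
Combining this with \eqref{eq:rn} for $U'=V^*$, the joint law of $(\eta,\Xi)$ on this event is
\[
P_U(d\eta)\,P^{\rm soup}_{U\setminus\eta}(d\Xi)=P^{\rm soup}_U(d\Xi)\,P_{V^*}(d\eta).
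\]
Given $(\eta,\Xi)$, the unexplored loops in $V^*$ form $\CLE$s in the components left by $\eta$. The loops outside $V^*$ are conditionally independent of them and of $\eta$ given $\Xi$. Thus, given the loops outside $V^*$, the curve is a CPI of the loops in $V^*$ up to our stopping time. A countable family of such stopping times exhausts the time before the trunk hits $\partial V^*\setminus I$. The continuity of the trunk completes the proof.
\end{proof}

\end{document}
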